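# Asymptotic Completeness with Solitons: the $\varphi^4_2$ Model in the Two-Phase Region

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two vacua of the $\varphi^4_2$ model with a deep double well were constructed in 1976 by Glimm, Jaffe and Spencer, and its soliton sectors by Fröhlich. We prove that this model has a complete particle interpretation. For all sufficiently deep wells,

- *i.)* both vacua have the split property for half-lines;
- *ii.)* the kink is a particle: the mass operator has an eigenvalue in the soliton sectors;
- *iii.)* every state, whatever its energy, is at large times a superposition of freely moving configurations of kinks, antikinks and neutral particles;
- *iv.)* the scattering matrix is unitary in each of the four sectors.

Statements *ii.)–iv.)* follow from a completeness theorem for two-dimensional theories with finitely many massive vacua.

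## List of Symbols

| Symbol | Meaning | Section |
|---|---|---|
| $\mathcal H_{\alpha\beta}$ | sector with vacuum $\alpha$ on the left and $\beta$ on the right | 1.2 |
| $J(a)$, $T_{ab}$ | cuts at one and at two points | 1.3, 2.2 |
| $k$, $\nu$ | particle counters | 2.1 |
| $\mathsf h,\mathsf j,\mathsf p,\mathsf s$ | energy and momentum densities and their currents | 3.2 |
| $\mu$ | asymptotic distribution of energy over velocities | 5.3 |

## Preface

Barata, Jäkel and Mund [BJM] establish three structural properties of the $\mathscr P(\varphi)_2$ model on de Sitter space. The free and the interacting theory have the same local algebras on a Cauchy surface, propagation has finite speed, and the boost generator is a weighted integral of the energy density. They also recall the long effort to understand the particles of these models on Minkowski space. The central question there is asymptotic completeness: is every state a scattering state? We use flat versions of the three properties to answer it in the presence of solitons.

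At weak coupling, completeness for two and three particles is due to Spencer and Zirilli [SZ] and to Combescure and Dunlop [CD]. Dereziński and Gérard [DeG] treated the model with a space cutoff, and Lechner [L] treated integrable models. Dybalski and Gérard [DyG] and Kruse [K] proved convergence theorems for particle detectors.

The two-phase region poses a further problem, which is left open in [DyG]. The vacuum sector contains kink–antikink pairs, so the Haag–Ruelle states built from observables cannot be complete. Moreover, no local operation can remove a kink, so Buchholz's bound on detectors [B] does not count kinks. The soliton sectors were constructed in [F, S], and their mass was estimated in [BFG].

We replace local annihilation operators by an operation that cuts a state into a left and a right part, each of which may carry topological charge. It is a time average of the half-line flip used in [S, Mü]; averaging below a spectral gap is Hastings' device [H]. The cut yields a bound on the number of particles and, in the spirit of [BDL], a stress-energy tensor. We then adapt the $N$-body methods of Deift and Simon, Mourre, Graf, Yafaev and Dereziński (see [DeG2]). Scattering states are ordered by velocity, as in Duell's construction [D].

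The main results are Theorems 1.5 and 8.2. They concern Minkowski space. We neither compute the masses nor exclude masses embedded in the continuum: every eigenvalue of the mass operator counts as a particle.

# Part I. Vacua and Solitons

## 1. The setting

### 1.1 Assumptions

Let $\mathfrak A$ be the $C^*$-inductive limit of the algebras $\mathfrak A(I)=\overline\bigotimes_{j\in I\cap\mathbb Z}\mathcal B(\mathcal K)$, with $I$ a bounded interval and $\mathcal K$ separable. The factors are called *cells*. Section 8.1 brings the $\varphi^4_2$ model into this form, without any approximation.

**(A1)** The Poincaré group, extended by the space reflection, acts by automorphisms $\tau_g$, normal on each $\mathfrak A(I)$ and weakly continuous in $g$. The action is causal up to a fixed length $d_0$. That is, $\tau_g\mathfrak A(I)\subset\mathfrak A(I')$, where $I'$ arises by enlarging $I$ by $d_0$, applying $g$, taking the causal shadow on the time-zero line, and enlarging by $d_0$ again.

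**(A2)** We are given finitely many distinct pure, locally normal, invariant states $\omega_\alpha$, with GNS spaces $\mathcal H_{\alpha\alpha}$ and vectors $\Omega_\alpha$. Each Hamiltonian has the simple eigenvalue $0$, and the rest of its spectrum lies in $[3m,\infty)$, $m>0$. Each vacuum is *split*: $\mathcal H_{\alpha\alpha}=\mathcal L_\alpha\otimes\mathcal R_\alpha$, where the cells $j\le0$ act on $\mathcal L_\alpha$ and the others on $\mathcal R_\alpha$.

We write $X(z)$ for a space-time translate, and $X(x)=e^{-ixP}Xe^{ixP}$.

**Definition 1.1.** Let $\Psi_n$ be unit vectors of uniformly bounded energy in some $\mathcal H_{\alpha\alpha}$, and let $\ell_n\to\infty$. A weak\* limit point of the states $A\mapsto\ell_n^{-1}\int_0^{\ell_n}\langle\Psi_n,A(x)\Psi_n\rangle dx$ is called a *background state*.

**(A3)** Every background state majorises a positive multiple of some $\omega_\alpha$.

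Thus (A3) says that no phase is missing from the list. We assume (A1)–(A3) up to the end of Section 7.

### 1.2 Soliton sectors

Set
$$\mathcal H_{\alpha\beta}=\mathcal L_\alpha\otimes\mathcal R_\beta,\qquad \mathcal H=\bigoplus_{\alpha,\beta}\mathcal H_{\alpha\beta}=\mathcal L\otimes\mathcal R .$$
The summands are inequivalent irreducible representations of $\mathfrak A$. Each is the only locally normal irreducible representation with its given restrictions, up to multiplicity, to the distant cells on the left and on the right.

The space $\mathcal H$ factorises in the same way at any point $x$. An operator on the first factor is said to be *left of $x$*, and one on the second *right of $x$*. Such operators may change the sector.

Let $\Sigma$ exchange the two factors $\mathcal R$ in $\mathcal H\otimes\mathcal H$. On tensor powers, $X_i$ denotes $X$ acting on the $i$-th factor, $\widehat X=\sum_iX_i$, and the Poincaré group acts diagonally.

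**Proposition 1.2.** *The vacuum representations extend to a continuous unitary representation $U$ of the connected Poincaré group on $\mathcal H$. It preserves the sectors, implements $\tau$ and satisfies the spectrum condition. There are local unitaries $u_g$ of the doubled chain such that*
$$U(g)\Sigma U(g)^*=c(g)\,\Sigma u_g .\tag{1.1}$$
*In each sector $c$ is a character, and hence trivial on translations.*

*Proof.* On the square of one fixed vacuum sector, put $u_g=\Sigma U(g)\Sigma U(g)^*$. It commutes with all distant cells, so it is local. We have $u_{gh}=u_g\tau_g(u_h)$ and $\operatorname{Ad}u_g\circ\tau_g=\operatorname{Ad}\Sigma\circ\tau_g\circ\operatorname{Ad}\Sigma$.

These are identities in the local algebras. Hence $u_gU(g)$ is a representation on every $\mathcal H_{\alpha\alpha}\otimes\mathcal H_{\beta\beta}$. Conjugated by $\Sigma$, it implements $\tau$ on $\mathcal H_{\alpha\beta}\otimes\mathcal H_{\beta\alpha}$. By irreducibility it is a product of two continuous projective representations.

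For a time translation $t$ and a space translation $x\gg|t|$, the definition gives $u_x^*U(t)u_x=u_t\,u_t(x)\,U(t)$. Take the expectation in $A(\Omega_\alpha\otimes\Omega_\beta)$, with $A$ local, and let $x\to\infty$. By clustering, the convolution of the spectral measures of $u_tU(t)$ in this vector and in $\Omega_\alpha\otimes\Omega_\beta$ is supported in $[0,\infty)$. So the Hamiltonian is bounded below on $\mathcal H_{\alpha\beta}$.

A space translation can change it only by a constant, which therefore vanishes. The boosts act affinely on $(H,P)$, with a unique fixed point. Taking this point as the origin gives a true representation, whose spectrum is Lorentz invariant and hence lies in the forward cone. Finally, $\Sigma U(g)\Sigma U(g)^*$ and $u_g$ are cocycles implementing the same automorphism, so they differ by a character. $\square$

We denote the boost generator by $K$, so that $i[H,K]=P$ and $i[P,K]=H$. The projection onto $\mathcal H_E=\{H<E\}$ is written $1_E$.

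An operator $A$ is right of $0$ exactly if $\Sigma A_1=A_2\Sigma$, and left of $0$ exactly if $[\Sigma,A_1]=0$. So (1.1) shows that translations map right operators to right operators, and left ones to left ones, with finite speed.

An operator is *almost local* if all the norms
$$|X|_N=\|X\|+\sup_{r\ge1}r^N\operatorname{dist}\big(X,\mathfrak A([-r,r])\big)$$
are finite, and similarly on tensor powers. Equivalently, its commutators with the unitaries left of $-r$ and right of $r$ are $O(r^{-\infty})$. This follows by averaging over amenable generating groups of such unitaries.

### 1.3 Cutting and gluing

The number $\langle\Omega_\alpha^{\otimes2},\Sigma\Omega_\alpha^{\otimes2}\rangle$ is the trace of the square of a density matrix, so it is positive. Let $\Sigma'$ be a smooth average of $\Sigma u_g$ over small boosts. The functionals $Z\mapsto\langle\Omega_\alpha^{\otimes2},Z_1\Sigma'\Omega_\alpha^{\otimes2}\rangle$ are non-zero and belong to inequivalent representations. So there is a local $Z$, smooth under boosts, on which they all equal $1$.

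**Definition 1.3.** Let $f$ be a real Schwartz function of integral one, with $\hat f$ supported in $|p|<m/4$. Put $\Omega=\sum_\alpha\Omega_\alpha$ and
$$S=\int f(z)\,(Z_1\Sigma')(z)\,d^2z,\qquad J\Psi=S(\Psi\otimes\Omega).$$

The operator $S$ is $\Sigma$ times an almost local operator, and it transfers energy less than $m/4$. The same holds for its space-time derivatives, and for $[\widehat K,S]$ up to sector-dependent multiples of $S$. Both $S$ and $S^*$ fix $\Omega_\alpha^{\otimes2}$.

We shall constantly use the *exchange relation*: up to $O(r^{-\infty})$, the operator $S(a)$ commutes with operators left of $a-r$ and exchanges the two copies on operators right of $a+r$. In particular, for such $L$ and $R$,
$$J(a)L\approx L_1J(a),\qquad J(a)R\approx R_2J(a).\tag{1.2}$$

**Lemma 1.4.** *Let $\mathcal H^\perp$ be the orthogonal complement of the vacua.*

*i.) $H\ge m$ on $\mathcal H^\perp$. Moreover, $J\Omega_\alpha=\Omega_\alpha^{\otimes2}$ and $J^*(\Omega_\alpha\otimes\Omega_\beta)=\delta_{\alpha\beta}\Omega_\alpha$.*

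*ii.) For $\Psi\in\mathcal H_{\alpha\beta}$, $J(x)\Psi$ tends to $\Psi\otimes\Omega_\beta$ as $x\to\infty$, and to $\Omega_\alpha\otimes\Psi$ as $x\to-\infty$.*

*iii.) For each $E$ there is $c>0$ such that $\ell^{-1}\int_0^\ell\|J(x)\Psi\|^2dx\ge c\|\Psi\|^2$ on $\mathcal H_E$, for all large $\ell$.*

*Proof.* Let $\alpha\neq\beta$, and let $\Phi\in\mathcal H_{\alpha\beta}$ and $\Psi\in\mathcal H_{\beta\alpha}$ be unit vectors of energies below $E$ and $E'$. Then
$$G_x=J(x)^*(\Phi\otimes e^{-2ixP}\Psi)\in\mathcal H_{\alpha\alpha}$$
has energy below $E+E'+m/4$. Approximate $\Phi$ by $L\Omega_\beta$ and $\Psi$ by $R\Omega_\beta$, with a left operator $L$ and a right operator $R$. By (1.2), $G_x$ is close to $LR(2x)\Omega_\beta$. Clustering gives, for local $A$,
$$\langle G_x,AG_x\rangle\to\langle\Phi,A\Phi\rangle,\qquad\langle G_x,A(x)G_x\rangle\to\omega_\beta(A).$$
Thus $G_x$ is not a multiple of $\Omega_\alpha$, and $E+E'\ge2m$. The space reflection exchanges the two soliton sectors, which therefore have the same energy spectrum. This proves the gap, and the rest of *i.)* follows from it.

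For *ii.)*, apply (1.2) to the vectors $L\Omega_\beta$ and $R\Omega_\alpha$.

If *iii.)* failed in a vacuum sector, some background state would vanish on $J^*J$. This contradicts (A3), since $\omega_\alpha(J^*J)=1$. The first limit above carries the inequality to the soliton sectors. $\square$

### 1.4 The completeness theorem

The *one-particle space* $\mathcal H^{(1)}\subset\mathcal H^\perp$ is the closed span of the eigenvectors of $M=(H^2-P^2)^{1/2}$. By boost covariance, the velocity $P/H$ has no eigenvalues on it.

Let $\mathcal F^+$ be the direct sum of the span of the vacua and, for $n\ge1$, of those subspaces of $(\mathcal H^{(1)})^{\otimes n}$ on which adjacent vacuum labels agree and the velocities increase. Define $\mathcal F^-$ with decreasing velocities.

**Theorem 1.5.** *Assume (A1)–(A3). Let $v_1<\dots<v_{n+1}$, and let $\Psi_j\in\mathcal H^{(1)}\cap\mathcal H_{\alpha_{j-1}\alpha_j}$ have velocities in a compact subset of $(v_j,v_{j+1})$.*

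*i.) There are uniformly bounded operators $R_{j,t}$ right of $v_jt$ such that $R_j(t)=e^{itH}R_{j,t}e^{-itH}$ satisfies $R_j(t)\Omega_{\alpha_{j-1}}\to\Psi_j$ as $t\to\infty$.*

*ii.) For any such operators the limit*
$$W^+(\Psi_1\otimes\dots\otimes\Psi_n)=\lim_{t\to\infty}R_n(t)\cdots R_1(t)\,\Omega_{\alpha_0}$$
*exists, and it depends only on the $\Psi_j$.*

*iii.) With $W^+\Omega_\alpha=\Omega_\alpha$, this defines a unitary from $\mathcal F^+$ onto $\mathcal H$ that intertwines the translations.*

*The limit $t\to-\infty$ likewise gives a unitary $W^-\colon\mathcal F^-\to\mathcal H$.*

# Part II. Counters and Conserved Densities

## 2. Counting particles

### 2.1 A universal counter

An operator is *null* if it annihilates all vacua (on tensor powers, all their products). It is *doubly null* if its adjoint is null as well. Put $Q_{ab}=J(a)^*J(b)$, $Q_r=Q_{-r,r}$ and
$$k=(1-J^*J)^2+(J-J(1))^*(J-J(1)),\qquad\nu=\sum_{j\in\mathbb Z}\langle j\rangle^{-4}k(j).$$
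The operator $k$ is positive, almost local and null. Write $\nu_x(\Psi)=\langle\Psi,\nu(x)\Psi\rangle$.

Telescoping $J(a)-J(b)$ gives, for integers $a<b$,
$$\|(1-Q_{ab})\Psi\|\le C\sum_{j=a}^b\|k(j)^{1/2}\Psi\|.\tag{2.1}$$
If $A$ is almost local and null, the exchange relation moves $A$ through $S(-r)^*S(r)$ to the second copy, where it annihilates $\Omega$. Thus $\|AQ_r\|\le Cr^{-N}|A|_N$, and therefore
$$|AQ_r|_N\le C\,r^{-N'}|A|_{N+N'}.\tag{2.2}$$

**Lemma 2.1.** *i.) If $A$ is almost local and null, then $A^*A\le C|A|_{10}^2\,\nu$.*

*ii.) If $X$ is almost local and doubly null, then $|\langle\Phi,X\Psi\rangle|\le C|X|_{40}\,\nu_0(\Phi)^{1/2}\nu_0(\Psi)^{1/2}$.*

*iii.) For $\Phi,\Psi\in\mathcal H_E$, the factor $|X|_{40}$ may be replaced by $\|X1_{E+m}\|^{1/2}|X|_{45}^{1/2}$.*

*On $\mathcal H\otimes\mathcal H$, i.) and ii.) hold with $\widehat\nu$. The space-time derivatives of $S$ also satisfy a bound of the form ii.).*

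*Proof.* *i.)* Let $r_i=2^{2^i}$, $A^{(0)}=A$ and $A^{(i+1)}=A^{(i)}Q_{r_i}$. These operators are null. By (2.2), $|A^{(i)}|_{10}\le C^i|A|_{10}$ and $\|A^{(i)}\|\le C^{i+1}r_i^{-5}|A|_{10}$. Insert (2.1) into $A=\sum_iA^{(i)}(1-Q_{r_i})$. This gives
$$\|A\Psi\|\le C|A|_{10}\sum_j\langle j\rangle^{-4}\|k(j)^{1/2}\Psi\|,$$
and the Schwarz inequality applies.

*ii.)* We have $|\langle\Phi,X\Psi\rangle|\le\|(XX^*)^{1/4}\Phi\|\,\|(X^*X)^{1/4}\Psi\|$. Use *i.)* and the inequality $\|B^{1/4}-B'^{1/4}\|\le\|B-B'\|^{1/4}$ for positive operators.

*iii.)* Write $X=(1-Q_r)^*X(1-Q_r)+X'$. By (2.1), the first term has constant $Cr^5\|X1_{E+m}\|$. By (2.2), $|X'|_{40}\le Cr^{-5}|X|_{45}$. Optimise in $r$.

On $\mathcal H\otimes\mathcal H$, use $Q_r\otimes Q_r$. The proof of *ii.)* only needs $X^*X$ and $XX^*$ to be almost local. $\square$

### 2.2 The number of particles

For $a<b$, define the double cut and its part with a non-empty middle piece:
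$$T_{ab}=(1\otimes J(b))J(a)\colon\mathcal H\to\mathcal H^{\otimes3},\qquad Y_{ab}=(1_{\mathcal H^\perp})_2\,T_{ab}.$$
Let $\operatorname{av}$ denote the average over $a\in[-2\ell,-\ell]$ and $b\in[\ell,2\ell]$.

**Theorem 2.2.** *For $\Psi\in\mathcal H_E$, $\ \int\nu_x(\Psi)\,dx\le C_E\|\Psi\|^2$.*

*Proof.* We first adapt the argument of [B] to $Y=Y_{ab}$. Let $c(E)$ be the supremum of $\sum_{j\in\mathbb Z}\|Y(j)\Psi\|^2$ over unit vectors in $\mathcal H_E$. The outer factors of $Y(j)\Psi$ have energy below $E-m/2$.

Let $\widetilde T_{123}=S_{23}(b)S_{12}(a)$, acting on five copies of $\mathcal H$. For $i<j$, the exchange relation gives
$$\widetilde T_{123}(i)\widetilde T_{145}(j)^*=\widetilde T_{345}(j)^*\widetilde T_{123}(i)+O(\langle i-j\rangle^{-\infty}).$$
With the same error, therefore,
$$Y(i)Y(j)^*=\big(1\otimes1\otimes Y(j)\big)^*\big(Y(i)\otimes1\otimes1\big).$$
Take finitely many vectors $\Phi^j$ whose outer factors have energy below $E-m/2$. The Schwarz inequality yields
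$$\Big\|\sum_jY(j)^*\Phi^j\Big\|^2\le\big(2c(E-m/2)+C\big)\sum_j\|\Phi^j\|^2.$$
By duality $c(E)\le2c(E-m/2)+C$. So $c(E)$ is finite, locally uniformly in $a,b$.

Now fix $\varepsilon>0$ and put $D=1-Q_r$. For large $r$, (2.2) and Lemma 2.1 give $\langle\Psi,k\Psi\rangle\le C\|D\Psi\|^2+\varepsilon\nu_0(\Psi)$. Two applications of Lemma 1.4 *iii.)* give $\|D(y)\Psi\|^2\le C\operatorname{av}\|T_{ab}D(y)\Psi\|^2$.

For $|y|\le\ell/2$, the operator $Z=T_{ab}D(y)-D(y)_2Y_{ab}$ is null, and all norms of $(Z^*Z)(-y)$ are $O(\ell^{-\infty})$. So for large $\ell$,
$$\langle\Psi,k(y)\Psi\rangle\le C\operatorname{av}\|D(y)_2Y_{ab}\Psi\|^2+2\varepsilon\nu_y(\Psi),\tag{2.3}$$
with $C$ independent of $\ell$.

Take $y=0$, translate by $j$, and sum with the weights $(1+|j|/R)^{-2}$. For $\varepsilon$ small, independently of $R\ge1$, the last term is absorbed on the left. Letting $R\to\infty$ bounds $\sum_j\langle\Psi,k(j)\Psi\rangle$. Translate $\Psi$ to obtain the integral. $\square$

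### 2.3 Compactness

The following is a form of the Haag–Swieca compactness condition.

**Lemma 2.3.** *If projections $F$ tend strongly to $1$, then $\|(1-F)_2T_{ab}1_E\|\to0$, locally uniformly in $a,b$.*

*Proof.* Let $F^L$ and $F^R$ be finite rank projections on the factors left and right of $I=[a-r,b+r]$. By the exchange relation,
$$\|(1-F^L)_2T_{ab}\|\le C\|(1-F^L)\Omega\|+O(r^{-\infty}),$$
and likewise for $F^R$. So it suffices to show that $1_{E+m}F^LF^R$ is compact.

Let $\psi_n=\zeta^L\otimes e_n\otimes\zeta^R$, with unit vectors $e_n\to0$ weakly. For $z$ in an open space-like set, the state of $U(z)\psi_n$ on $\mathfrak A(I)$ is normal and independent of $n$. Hence $\langle\psi_n,U(z)\psi_n\rangle\to0$ there.

A vague limit of the spectral measures of the $\psi_n$ is thus supported in the forward cone, and its Fourier transform vanishes on an open set. By analyticity it is zero. So $1_{E+m}\psi_n\to0$. $\square$

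## 3. The stress-energy tensor

### 3.1 Densities

**Definition 3.1.** A *density* is a series $X=\sum_nX^{(n)}$ of doubly null, almost local operators with uniformly bounded energy transfer. We require $|X^{(n)}|_N\le C_N^{n+1}$ and $\|X^{(n)}1_E\|=O(2^{-nN})$ for all $N$ and $E$.

Put $X[g]=\int g(x)X(x)\,dx$. By Lemma 2.1 *iii.)* and Theorem 2.2,
$$\|X[g]\Psi\|^2\le C_E\int|g(x)|^2\nu_x(\Psi)\,dx\le C_E'\|g\|_\infty^2\|\Psi\|^2,\qquad\Psi\in\mathcal H_E.\tag{3.1}$$
We write $O_{ab}$ for any operator with $\|O_{ab}\Psi\|^2\le C_E(\nu_a(\Psi)+\nu_b(\Psi))$ on each $\mathcal H_E$, uniformly in $a,b$. Put $O_a=O_{aa}$.

**Lemma 3.2.** *Let $X$ be a density and $g$ bounded. Let $I_1,I_2,I_3$ be the intervals into which $a<b$ divide the line. Then $J(a)^*J(a)=1+O_a$, $\ T_{ab}^*T_{ab}=1+O_{ab}$, and*
$$X[g]_1J(a)=J(a)X[g1_{<a}]+O_a,\qquad X[g]_2J(a)=J(a)X[g1_{>a}]+O_a,$$
$$X[g]_iT_{ab}=T_{ab}X[g1_{I_i}]+O_{ab}.$$
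*For $a,b$ in a bounded set, the errors are uniform over $|g(x)|\le1+|x|$.*

*Proof.* The operator $Z=X^{(n)}(u)_2J-1_{u>0}\,JX^{(n)}(u)$ is null. The exchange relation gives $|Z^*Z|_{45}\le C^{n+1}\langle u\rangle^{-16}$, while $\|Z1_E\|=O(2^{-nN})$. By Lemma 2.1 *iii.)*,
$$\|Z\Psi\|\le C2^{-n}\langle u\rangle^{-4}\nu_0(\Psi)^{1/2}.$$
Sum over $n$, integrate over $u$, and translate by $a$. The first factor is treated in the same way.

The same argument for $k^{1/2}$, using Lemma 2.1 *ii.)*, gives $J(a)^*\nu(b)_2J(a)\le C(\nu(a)+\nu(b))$. Hence $(1\otimes O_b)J(a)=O_{ab}$, and the statements for $T_{ab}$ follow by composition. $\square$

### 3.2 Conservation laws

**Proposition 3.3.** *There are symmetric densities $\mathsf h,\mathsf j,\mathsf p,\mathsf s$ such that $\mathsf h[1]=H$, $\mathsf p[1]=P$ and, for bounded Lipschitz $g$,*
$$i[H,\mathsf h[g]]=\mathsf j[g'],\qquad i[H,\mathsf p[g]]=\mathsf s[g'].$$

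*Proof.* Let $X$ be $H$ or $P$. Define
$$\Theta^n(B)=\int4^{-n}f(2^{-n}z)\,J(z)^*B_2J(z)\,d^2z,\qquad C^{(n)}=\prod_{i=0}^{n-1}\big(1-\Theta^i(1)\big).$$
By (3.1), the $i$-th factor is $O(2^{-i})$ on each $\mathcal H_E$. Its energy transfer is $O(2^{-i})$ as well. So $\|C^{(n)}1_E\|$ decays faster than any exponential, and $\sum_nC^{(n)}\Theta^n(1)=1$ on bounded energies.

Put $e=\sum_nC^{(n)}\Theta^n(X)$. It represents the part of $X$ located right of the origin. We have
$$e-e(z)^*=-i\sum_{n,n'}C^{(n)}\,G'(0)\,C^{(n')}(z)^*,\qquad G(s)=\Theta^n(e^{isX})\,\Theta^{n'}(e^{-isX})(z).$$
By (1.2), both factors of $G(s)$ almost commute with distant left operators, and they translate distant right operators in opposite directions. So $G(s)$ is almost local, with norms polynomial in $s$, $2^n$ and $2^{n'}$. Both $G(s)$ and $G(s)^*$ fix the vacua.

On $\mathcal H_E$ the function $G$ has bounded frequencies. Mollify it at scale $2^{-n''}$, using a function whose Fourier transform equals one near zero. This does not change $G'(0)1_E$ once $n''$ is large. Telescoping in $n''$ and grouping the terms by $\max(n,n',n'')$ shows that $e-e(z)^*$ is a density, locally uniformly in $z$.

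Replace $e$ by its real part, smeared with a test function of integral one. Then $-\partial_xe$ and $\partial_te$ are densities, and they satisfy the continuity equation. By Lemma 1.4 *ii.)*, $e(x)$ tends weakly to $0$ as $x\to\infty$, and to $X$ as $x\to-\infty$. Hence $-\partial_xe$ integrates to $X$. $\square$

Let $\mathcal Y\Psi$ be the function $(x,a,b)\mapsto Y_{ab}(x)\Psi$, with norm given by $\|\mathcal Y\Psi\|^2=\int dx\operatorname{av}\|Y_{ab}(x)\Psi\|^2$. For fixed $\ell$ it is bounded on each $\mathcal H_E$.

**Corollary 3.4.** *i.) For large $\ell$, $\ \|\mathcal Y\Psi\|^2\ge c_E\,\ell\,\|\Psi\|^2$ on $\mathcal H_E\cap\mathcal H^\perp$.*

*ii.) For each density $X$, the norm $\|(\widehat{X[1]}\,\mathcal Y-\mathcal YX[1])1_E\|$ is bounded uniformly in $\ell$.*

*iii.) For fixed $\ell$, $\ \|(1-F)_2\mathcal Y1_E\|\to0$ if projections $F$ in $\mathcal H^\perp$ tend strongly to $1_{\mathcal H^\perp}$.*

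*Proof.* Integrate (2.3) over $|y|\le\ell/2$, applying Theorem 2.2 in the middle factor. Then integrate over all translates. This gives $\ell\int\nu_x(\Psi)dx\le C\|\mathcal Y\Psi\|^2$. By (3.1), $m^2\|\Psi\|^2\le\|H\Psi\|^2\le C\int\nu_x(\Psi)dx$, which proves *i.)*.

Lemma 3.2 gives *ii.)*. For *iii.)*, the operator $Y_{ab}^*(1-F)_2Y_{ab}$ is null, and by (1.2) it is almost local uniformly in $F$. Apply Lemmas 2.1 *iii.)* and 2.3. $\square$

## 4. The centre of energy

Call $\Psi$ *localised* if $\langle\Psi,k(x)\Psi\rangle=O(|x|^{-\infty})$. Let $A_r$ be uniformly bounded null operators which lie, up to $O(r^{-\infty})$, in $\mathfrak A(\pm[\varepsilon r,r])$. Inserting a suitable $1-Q_{ab}$ and using (2.1), we get $\|A_r\Psi\|=O(r^{-\infty})$.

Hence localised vectors are mapped to localised vectors by Poincaré transformations, by test functions of $(H,P)$ and by almost local operators. They are dense, since contracting the second factor of $\Sigma(\Omega_\alpha\otimes\Omega_\beta)$ with any vector gives one.

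Let $\mathcal D$ be the space of localised vectors of bounded energy. By (1.2), $T_{ab}^*$ maps products of three such vectors into $\mathcal D$. For a density $X$, the operator $X[1]$ preserves $\mathcal D$: in $k(x)^{1/2}X^{(n)}(y)\Psi$, commute the operators if $|y|<|x|/2$, and use the localisation of $\Psi$ otherwise. By (3.1), $\mathsf h[x]$ is defined on $\mathcal D$.

**Proposition 4.1.** *We have $\mathcal D\subset D(K)$, and $\Delta=K-\mathsf h[x]$ is bounded on each $\mathcal H_E$. Consequently*
$$\sup_\theta\Big\|\int_0^\theta e^{isH}(\mathsf j[1]-P)e^{-isH}\,ds\ 1_E\Big\|<\infty.\tag{4.1}$$

*Proof.* Smearing over boosts shows that $\mathcal D'=\mathcal D\cap D(K)$ meets each $\mathcal H_E$ in a dense set. On $\mathcal D'$ the operator $\Delta$ is symmetric and null. It has bounded energy transfer and commutes with space translations.

Suppose that $\Delta$ is bounded on $\mathcal H_{E-m/2}$, and let $\Psi\in\mathcal D'\cap\mathcal H_E$. By Corollary 3.4, there are finitely many $\zeta\in\mathcal D'\cap\mathcal H^\perp$, independent of $\Psi$, with
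$$\|\Delta\Psi\|^2\le C\sum_\zeta\int dx\operatorname{av}\|B(x)\Delta\Psi\|^2,\qquad B=\langle\zeta|_2T_{ab}.$$
Tested against products of vectors in $\mathcal D'$, Lemma 3.2 gives
$$B\Delta=(\Delta_1+\Delta_3)B+\langle\Delta\zeta|_2T_{ab}-\langle\zeta|_2(\widehat KT_{ab}-T_{ab}K)+O_{ab}.$$
Both factors of $B(x)\Psi$ have energy below $E-m/2$, where $\Delta$ is bounded. The operator $B$ and the second and third terms are null, because $\zeta,\Delta\zeta\in\mathcal H^\perp$. By Lemma 2.1 their squares are dominated by $C\nu$. Theorem 2.2 now bounds $\|\Delta\Psi\|$ by $C\|\Psi\|$, which completes the induction on $E$.

Smearing $\Psi\in\mathcal D$ over boosts gives uniformly localised approximants, on which $K$ is bounded. So $\Psi\in D(K)$. Finally, $i[H,\Delta]=P-\mathsf j[1]$, which gives (4.1). $\square$

# Part III. Scattering Theory

## 5. The asymptotic energy distribution

### 5.1 Macroscopic observables

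Fix $E_0$ and a real $\chi\in C_c^\infty$ which equals one from $0$ to far beyond $E_0$. For functions of $z=x/t$, put
$$X[g]_t=\chi(H)X[g(\cdot/t)]\chi(H),\qquad\mathbf D=\partial_t+i[H,\cdot\,],\qquad\Psi_t=e^{-itH}\Psi.$$
Limits of families $A_t$ are taken in the Heisenberg picture, that is, for $e^{itH}A_te^{-itH}$.

The letter $\kappa$ denotes some positive exponent. We write $A\equiv B$ if $\|1_E(A_t-B_t)1_E\|=O(t^{-\kappa})$ for every $E<E_0$. A bounded family is *slow* if $[H,A_t]=O(t^{-\kappa})$. Multiplication by slow families preserves $\equiv$.

**Lemma 5.1.** *Consider smooth functions $g$ that vanish near $-\infty$ and are constant near $+\infty$. The families $\mathsf h[g]_t$ and $\mathsf p[g]_t$ are slow, and they all commute up to $O(t^{-1/2})$. There is a self-adjoint family $\tilde{\mathsf h}[g]_t=\mathsf h[g]_t+O(t^{-3/4})$ with*
$$t\mathbf D\tilde{\mathsf h}[g]_t=\mathsf p[g']_t-\mathsf h[zg']_t+O(t^{-1/4}).\tag{5.1}$$

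*Proof.* The commutators of these families with $H$ and $P$ are $O(1/t)$. If $a$ is distributed with density $O(1/t)$, then $O_a$ is $O(t^{-1/2})$ in root mean square, by Theorem 2.2. So Lemma 3.2 gives, on bounded energies,
$$X[g(\cdot/t)]=\int g'(y)\,J(ty)^*X[1]_2J(ty)\,dy+O(t^{-1/2}).\tag{5.2}$$
To the same accuracy, $J(ty)$ intertwines each of our families with its sum over both factors. This sum almost commutes with $H_2$ and $P_2$, which proves the commutator bound.

Let $\mathsf r=\mathsf j-\mathsf p$ and $\theta=t^{1/4}$. In mean square, $J(ty)$ intertwines the evolutions over times $s\le\theta$ up to $O(\theta t^{-1/2})$. By (5.2) and (4.1), the average of $e^{isH}\mathsf r[g']_te^{-isH}$ over $[0,\theta]$ is therefore $O(t^{-1/4})$. Hence
$$\tilde{\mathsf h}[g]_t=\mathsf h[g]_t+\frac1t\int_0^\theta\Big(1-\frac s\theta\Big)e^{isH}\mathsf r[g']_te^{-isH}ds$$
satisfies (5.1). $\square$

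**Lemma 5.2.** *Let $g\ge0$ be Lipschitz, unimodal and of compact support.*

*i.) $\mathsf h[g]_t\ge-Ct^{-1/2}$.*

*ii.) Let $g\ge c>0$ near a compact interval $I$, and let $\phi$ be smooth with support in $(-\infty,cm)$. Then for $\Psi\in\mathcal H_E$, $E<E_0$,*
$$\int_{tI}\nu_x\big(\phi(\mathsf h[g]_t)\Psi\big)\,dx\le Ct^{-\kappa}\|\Psi\|^2.$$

*Proof.* *i.)* Since $T_{ab}\mathsf h[1_{(a,b)}]=H_2T_{ab}+O_{ab}$, we have
$$\langle\Psi,\mathsf h[1_{(a,b)}]\Psi\rangle\ge-C\|\Psi\|\big(\nu_a(\Psi)+\nu_b(\Psi)\big)^{1/2}.$$
Integrate over the level sets of $g(\cdot/t)$, whose end points have density $O(1/t)$.

*ii.)* Let $I'$ be a slightly larger interval. Let $a/t$ and $b/t$ be uniformly distributed in small intervals on either side of $I'$, within $\{g\ge c\}$. The resulting map $\mathbf T=(T_{ab})$ is isometric up to $O(t^{-1/2})$. By Lemma 3.2, it intertwines $\mathsf h[g]_t$ to this accuracy with
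$$B=(\mathsf h[g]_t)_1+\big(cH+\mathsf h[(g-c)_+]_t\big)_2+(\mathsf h[g]_t)_3.$$
By Duhamel's formula it also intertwines $\phi(\mathsf h[g]_t)$ with $\phi(B)$.

Where the middle factor lies in $\mathcal H^\perp$, part *i.)* gives $B\ge cm-o(1)$, so $\phi(B)=0$. Thus the middle factor of $\mathbf T\phi(\mathsf h[g]_t)\Psi$ is a vacuum, up to $O(t^{-\kappa})$. Since $\mathbf Tk[1_{tI'}]\approx k[1_{tI'}]_2\mathbf T$, the claim follows. $\square$

The lemma also holds for the additive observables on $\mathcal H\otimes\mathcal H$, since by *i.)* an upper bound on the sum bounds each summand. The next subsection therefore applies there too.

### 5.2 A convex propagation observable

Fix a velocity $v$ and a step $s>0$. Let $\rho$ be a smooth, even, unimodal probability density supported in $|z|\le s/8$. For $j$ in a finite range, put $G_j=(\,\cdot-v-js)_+*\rho$ and
$$a_j=\tilde{\mathsf h}[G_j-G_0]_t,\qquad b_j=\mathsf p[G_j']_t+\mathsf h[G_j-zG_j']_t,\qquad w_j=b_j-b_0-a_j.$$
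Then $t\mathbf Da_j=w_j+O(t^{-\kappa})$, and $t\mathbf Db_j$ is a sum of terms $X[h]_t$ with $h$ supported in $|z-v-js|\le s/8$.

For smooth $F$, cut off far away, let $F(a)=\int\hat F(\lambda)e^{i\lambda\cdot a}d\lambda$. By Duhamel's formula, the following hold up to $O(t^{-\kappa})$ times a fixed $C^N$-norm of $F$:

- the calculus is multiplicative, and agrees with the spectral calculus for functions of one linear combination of the $a_j$;
- it respects commutation and intertwining relations;
- $t\mathbf DF(a)=\sum_j\partial_jF(a)w_j$.

By (3.1), only the values of $F$ on $\mathcal C=\{|a_j-a_{j'}|\le C_0s|j-j'|\text{ for all }j,j'\}$ matter. Here $C_0$ does not depend on $s$.

Call a real $F$ *admissible* if $\sigma=\sum_j\partial_jF$ is constant and the following holds on $\mathcal C$. The derivative $\partial_jF$ vanishes for the two extreme indices, and for the others it is supported where
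$$d_j:=a_{j+1}+a_{j-1}-2a_j\le ms/4.$$
Define $M_F=F(a)+\operatorname{Re}\sum_j\partial_jF(a)(b_j-a_j)$.

**Lemma 5.3.** *Let $F$ be admissible and convex on $\mathcal C$. Put $Z=(F''+t^{-\varepsilon})^{1/2}(a)\,w$, with $\varepsilon$ small. Then $t\mathbf DM_F\equiv Z^*Z$. For $E<E_0$, the family $1_EM_F1_E$ converges strongly, and*
$$\int_1^\infty\|Z\Psi_t\|^2\,\frac{dt}t\le C\|\Psi\|^2,\qquad\Psi\in\mathcal H_E.\tag{5.3}$$

*Proof.* Since $\sum_j\partial_j\partial_{j'}F=0$, the chain rule gives
$$t\mathbf DM_F\equiv w\cdot F''(a)w+\operatorname{Re}\sum_j\partial_jF(a)\,t\mathbf Db_j.$$
Up to $O(t^{-\kappa})$, the operator $d_j$ equals $\mathsf h[g]_t$ for a smoothed tent $g$ of height $s$. This tent exceeds $s/2$ for $|z-v-js|\le s/4$. By Lemma 5.2 and (3.1), the last sum is $\equiv0$.

So the bounded family $1_EM_F1_E$ is increasing, up to an error integrable in norm. Both conclusions follow. $\square$

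We now construct such functions. Let $\vartheta=ms/24$, and let $\theta_j$ be independent random variables with a smooth density supported in $[-\vartheta,\vartheta]$. The function
$$F_i(a)=\mathbb E\max_{|j-i|\le n}\big(a_j-\vartheta(j-i)^2+\theta_j\big)\tag{5.4}$$
is smooth and convex, with $\sigma=1$.

If $\partial_jF_i(a)\ne0$, then $j$ is a maximiser for some $\theta$. On $\mathcal C$, comparison with the index $i$ gives $|j-i|<n$, for an $n$ depending only on $C_0/m$. Comparison with $j\pm1$ then gives $d_j\le6\vartheta$. Thus $F_i$ is admissible. Moreover $|F_i-a_i|\le C_1s$ on $\mathcal C$, with $C_1$ independent of $s$.

### 5.3 Existence of the limit

Let $\Pi=\mathsf s[1]$ be the total pressure.

**Theorem 5.4.** *For bounded continuous $g$, the operators $\mathsf h[g(\cdot/t)]$ converge strongly on bounded energies. The limits commute with each other and with the translations. In their joint spectral representation they equal $\mu(g)$, where $\mu$ is a finite sum of positive point masses. Moreover,*

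*i.) $\mu(1)=H$ and $\mu(z)=P$;*

*ii.) $\langle\Psi,\mu(z^2)\Psi\rangle$ is the limit of the twice iterated time averages of $\langle\Psi_t,\Pi\Psi_t\rangle$;*

*iii.) if $\Psi$ lies in the subspace where $\mu$ vanishes on an open set $O$, then $\int_{tI}\nu_x(\Psi_t)dx\to0$ for every closed interval or half-line $I\subset O$;*

*iv.) $\mu=H\delta_{P/H}$ on $\mathcal H^{(1)}$.*

*In ii.) and iii.), $\Psi$ has bounded energy.*

*Proof.* We have $\mathbf D(tF_0(a))\equiv M_{F_0}-b_0$. By Lemma 5.3, the family $F_0(a)+t^{-1}\int_1^tb_0\,dt'$ converges. Since $a_0=0$, its first term has norm at most $C_1s+o(1)$.

Subtract the corresponding family for a second velocity $v'$, use (5.1), and let $s\to0$. This proves convergence for $g=(z-v)_+-(z-v')_+$, and by (3.1) for all $g\in C_c(\mathbb R)$.

For $\Psi\in\mathcal D$, causality gives
$$\int_{|x|>3t}\nu_x(\Psi_t)\,dx\to0.\tag{5.5}$$
This extends by density to all $\Psi$ of bounded energy, so only $g|_{[-3,3]}$ matters. Commutativity and positivity follow from Lemmas 5.1 and 5.2 *i.)*.

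Lemma 5.2 *ii.)* and (5.5) give *iii.)*. Applied to tents with rational data, the same lemma shows that $\mu$ vanishes on $(y-s/8,y+s/8)$ whenever $\mu([y-s,y+s])<m/2$. So every point of the support is an atom of mass at least $m/2$.

For *i.)* and *ii.)*, integrate the relations
$$\mathbf D(t\tilde{\mathsf h}[g]_t)\equiv\mathsf h[g-zg']_t+\mathsf p[g']_t,\qquad\mathbf D(t\,\mathsf p[g']_t)=\mathsf p[g'-zg'']_t+\mathsf s[g'']_t,$$
with $g=z$ or $g=z^2$ on $[-3,3]$, and use (5.5).

For *iv.)*, let $\Psi$ have mass $m_0$ and put $\omega(p)=(p^2+m_0^2)^{1/2}$. For $\phi\in C_c^\infty$, the vector $e^{-itH}\phi(P)\Psi$ is approximated, uniformly in $t$, by
$$e^{-it\omega(P)}\phi(P)\zeta=\int f_t(x)e^{-ixP}\zeta\,dx,\qquad\zeta\in\mathcal D.$$
By non-stationary phase, $f_t$ is negligible unless $x/t$ is close to $\omega'(\operatorname{supp}\phi)$. So $\mu$ is supported in this set on $\phi(P)\Psi$. $\square$

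## 6. States with a single velocity

**Theorem 6.1.** *The subspace on which $\mu$ has exactly one atom is $\mathcal H^{(1)}$.*

We need a Mourre estimate. For $p=(p_0,p_1)\ne0$, let $r(p)$ be the limit, as $\delta\to0$, of the infimum of $\langle\Psi,\Pi\Psi\rangle$ over unit vectors with energy-momentum within $\delta$ of $p$. It is lower semicontinuous, and equals $+\infty$ off the spectrum.

Let $r_2(p)$ be the minimum of $\sum_ir(p^i)$ over the decompositions of $p$ into two or three non-zero vectors. Let $\mathcal Z$ be the countable set of finite sums of eigenvalues of $M$.

**Proposition 6.2.** *We have $r(p)\ge p_1^2/p_0$. The inequality is strict unless the mass of $p$ lies in $\mathcal Z$.*

*Proof.* *Step 1: bound parts.* For $\zeta\in\mathcal H_E\cap\mathcal H^\perp\cap D(K)$, define $\Gamma_\zeta f=\int f(x)e^{-ixP}\zeta\,dx$ on $L^2(\mathbb R)$. Its squared norm is $2\pi$ times the supremum of the spectral density of $P$ in $\zeta$. The operator $\operatorname{Re}(H^{-1}K)$ is canonically conjugate to $P$, which bounds the derivative of this density in $L^1$. Hence
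$$\|\Gamma_\zeta\|^2\le C_E\|\zeta\|\big(\|\zeta\|+\|K\zeta\|\big).$$
Let $m_0$ be the mass of $p$. Since $M$ commutes with $K$, we obtain
$$\big\|1_{\{0<|M-m_0|<\delta\}}\Gamma_\zeta\big\|\to0\qquad(\delta\to0).\tag{6.1}$$

Pass to an ultrapower of $\mathcal H^\perp$. Let $\mathcal T$ be the closed span of the sequences $(\Gamma_\zeta f_n)$, with $\zeta\in\mathcal D\cap\mathcal H^\perp$ and $f_n$ bounded in $L^2$. It reduces all test functions of $(H,P)$, and also $\chi(H)\Pi\chi(H)$.

The value $r(p)$ is attained on a unit joint eigenvector of $(H,P)$ in the ultrapower. Its components $\Psi'\in\mathcal T$ and $\Psi''\in\mathcal T^\perp$ are again eigenvectors, and $\Pi$ has no matrix element between them.

By (6.1), the part of $\Psi'$ off the mass shell $M=m_0$ is orthogonal to $\mathcal T$, so it vanishes. Thus $\Psi'=0$ unless $m_0$ is an eigenvalue. The compression of $\Pi$ to a mass shell commutes with $P$, hence with $H$. By Theorem 5.4 *ii.)* and *iv.)* it equals $P^2/H$. Therefore
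$$\langle\Psi',\Pi\Psi'\rangle=\|\Psi'\|^2\,p_1^2/p_0.$$

*Step 2: separated clusters.* Let $\lambda<r_2(p)$. Let $\phi$ be a real test function supported near $p$, with $\phi(p)=1$. Put $B=\phi(H,P)(\Pi-\lambda)\phi(H,P)$, and define $B^{(3)}$ on $\mathcal H^{\otimes3}$ by the same formula with $\widehat H,\widehat P,\widehat\Pi$.

We claim that $B^{(3)}\ge0$ where at least two factors lie in $\mathcal H^\perp$, provided the support of $\phi$ is small. By compactness, there is a continuous $\tilde r<r$ with $\sum_i\tilde r(p^i)>\lambda$ for all decompositions of points near $p$. Moreover, $\Pi\ge\tilde r(H,P)$ on the spectral subspaces of all sufficiently small sets in the relevant compact region. Apply this to each non-vacuum factor, at fixed energy-momentum of the other factors, and add. This proves the claim.

*Step 3.* Suppose that $B$ has a point $-c<0$ in its spectrum on $\mathcal T^\perp$. Let $\Psi\in\mathcal T^\perp$ be a unit vector of bounded energy with $\|(B+c)\Psi\|\le\varepsilon$.

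The component of $\mathcal Y\Psi$ with vacua in both outer factors vanishes. Indeed, by Corollary 3.4 *iii.)* it suffices to test the middle factor with finitely many $\zeta\in\mathcal D\cap\mathcal H^\perp$. The result is $\Gamma_{\zeta'}^*\Psi=0$, where $\zeta'=T_{ab}^*(\Omega_\alpha\otimes\zeta\otimes\Omega_\beta)$ and $\Gamma_{\zeta'}$ is norm continuous in $a,b$.

Step 2 and Corollary 3.4 now give
$$c\,(c_E\ell)^{1/2}\le\|(B^{(3)}+c)\mathcal Y\Psi\|\le C+\varepsilon\|\mathcal Y1_E\|.$$
This is false if we choose first $\ell$ large and then $\varepsilon$ small. So $B\geq0$ on $\mathcal T^\perp$, and $\langle\Psi'',\Pi\Psi''\rangle\ge r_2(p)\|\Psi''\|^2$.

*Step 4.* Use induction on $p_0$, in steps of $m$. The function $p_1^2/p_0$ is subadditive, with equality only for parallel vectors, whose masses add. Hence $r_2(p)\ge p_1^2/p_0$, with equality only if $m_0\in\mathcal Z$. Steps 1 and 3 give the claim. $\square$

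*Proof of Theorem 6.1.* On the subspace in question, $\mu(z^2)=P^2/H$. Suppose that its spectrum contained a point $p$ with mass outside $\mathcal Z$. A vector with energy-momentum close to $p$ would then contradict Theorem 5.4 *ii.)* and Proposition 6.2. So the mass spectrum on this subspace is countable, hence pure point. The converse is Theorem 5.4 *iv.)*. $\square$

## 7. The wave operators

### 7.1 Cutting at infinite time

Let $O$ be a bounded open interval. Let $\mathcal H(O^c)$ be the subspace on which $\mu(O)=0$. Let $\mathcal H^<$ and $\mathcal H^>$ be the subspaces on which $\mu$ is supported to the left and to the right of $O$. For $v\in O$ and a narrow density $\rho$, put
$$\bar J_t=\int\rho(y-v)J(ty)\,dy.$$

**Proposition 7.1.** *The family $\bar J_t$ converges strongly on $\mathcal H(O^c)$ to a unitary*
$$J^+\colon\mathcal H(O^c)\to\bigoplus_{\alpha,\beta,\gamma}\mathcal H^<_{\alpha\gamma}\otimes\mathcal H^>_{\gamma\beta},$$
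*and $\bar J_t^*$ converges strongly to its inverse. The limit does not depend on $v$ or $\rho$, and it carries $\mu$ to $\mu_1+\mu_2$.*

We write $\Phi\times\Psi=J^{+*}(\Phi\otimes\Psi)$.

*Proof.* It suffices to consider vectors of bounded energy.

*Convergence.* With the functions (5.4), put $F=\phi(F_N+F_{-N}-2F_0)$. Here $\phi=1$ on $[-5C_1s,5C_1s]$, and $\phi$ is supported in $[-6C_1s,6C_1s]$. Choose $N>20C_1/m$, and then $s$ so small that the whole grid lies well inside $O$.

The function $F$ is admissible. On $\mathcal H(O^c)$ the limits of the $a_j$ are affine in $j$, so $M_F\to1$. On the support of $F$ we have $a_N+a_{-N}-2a_0<mNs/2$. Since
$$t\mathbf D\bar J_t=\int\rho(x/t-v)\Big(\partial_0J+\frac xt\,\partial_1J\Big)(x)\,dx,$$
Lemmas 2.1 and 5.2 give $t(\mathbf D\bar J_t)M_F\equiv0$.

The function $\Lambda=\log(e^{F_N}+e^{F_0}+e^{F_{-N}})$ is admissible. Its Hessian is an average of the three $F_i''$ plus the covariance of the three gradients. The weights are bounded below on $\mathcal C$, so $\pm F''\le C\Lambda''$. Hence $F$ is a difference of admissible convex functions.

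By Lemma 3.2, $\bar J_t$ intertwines the $a_j$ and $b_j$ with their additive versions on $\mathcal H\otimes\mathcal H$. So $t\mathbf D(\bar J_tM_F)$ is equivalent to a difference of two terms $\widetilde Z^*\bar J_tZ$. Here $Z$ is as in Lemma 5.3, and $\widetilde Z$ is its version on $\mathcal H\otimes\mathcal H$.

The estimate (5.3), used on both sides, shows that $1_E\bar J_tM_F1_E$ converges strongly. The left projection can be removed, because the family is slow. The same argument applies to $\bar J_t^*$, with $M_F$ formed on $\mathcal H\otimes\mathcal H$.

*Isometry.* By Theorem 5.4 *iii.)* and Lemma 2.1, $(J(x)-J(x'))\Psi_t\to0$ uniformly for $x/t,x'/t$ in compact subsets of $O$. So the limit does not depend on $v$ or $\rho$. It is isometric because $J(x)^*J(x)=1+O_x$. By Lemma 3.2, it carries the parts of $\mu$ to the left and to the right of $O$ to $\mu_1$ and $\mu_2$.

*Surjectivity.* Let $\Phi\in\mathcal H^<_{\alpha\gamma}$ and $\Psi\in\mathcal H^>_{\gamma\beta}$. For $\Phi$ the same estimate lets us move the cut to $+\infty$, and for $\Psi$ to $-\infty$. Lemma 1.4 *ii.)* then gives $\Phi\times\Omega_\gamma=\Phi$ and $\Omega_\gamma\times\Psi=\Psi$. Define
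$$L_t=\bar J_t'^{\,*}(\Phi_t\otimes\,\cdot\,),\qquad R_t=\bar J_t''^{\,*}(\,\cdot\,\otimes\Psi_t),\tag{7.1}$$
with cuts $\bar J'$ and $\bar J''$ placed in $O$ to the left and to the right of $\bar J$.

By (1.2), these are bounded left and right operators, up to $O(t^{-\infty})$. They satisfy $L_t\Omega_\gamma-\Phi_t\to0$ and $R_t\Omega_\gamma-\Psi_t\to0$. Using (1.2) again,
$$\bar J_t^*(L_t\Omega_\gamma\otimes R_t\Omega_\gamma)\approx L_tR_t\Omega_\gamma,\qquad\bar J_tL_tR_t\Omega_\gamma\approx L_t\Omega_\gamma\otimes R_t\Omega_\gamma.$$
Hence $J^+(\Phi\times\Psi)=\Phi\otimes\Psi$. $\square$

### 7.2 Proof of Theorem 1.5

Statement *i.)* follows from (7.1), with the cut slightly to the right of $v_j$.

For *ii.)*, place the cut slightly to the left of $v_j$. Let $\Phi$ have right vacuum $\alpha_{j-1}$ and all its velocities to the left of the cut. Then $\Phi=\Phi\times\Omega_{\alpha_{j-1}}$. Since $R_{j,t}\bar J_t^*\approx\bar J_t^*(1\otimes R_{j,t})$, we get $R_j(t)\Phi\to\Phi\times\Psi_j$. By induction, the limit in *ii.)* is $(\cdots(\Psi_1\times\Psi_2)\cdots)\times\Psi_n$.

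For *iii.)*, fix a finite partition of the velocity axis. Consider product vectors whose factors lie in distinct open intervals of the partition. On products using the same intervals, $W^+$ preserves scalar products, by Proposition 7.1. Products using different intervals have orthogonal images, because $\mu$ distinguishes them.

Refining the partition, we obtain an isometry on $\mathcal F^+$. It carries $\sum_jH_j\delta_{P_j/H_j}$ to $\mu$, and so it intertwines the translations.

Suppose that its range contains $\mathcal H_{E-m}$. The measure $\mu$ has finitely many atoms. So $\mathcal H_E\cap\mathcal H^\perp$ is spanned by vectors for which some rational interval $O$ is free of atoms and has exactly one atom to its right.

By Proposition 7.1 and Theorem 6.1, such a vector lies in the closed span of products $\Phi\times\Psi$ with $\Psi\in\mathcal H^{(1)}\cap\mathcal H^>$ and $\Phi\in\mathcal H^<\cap\mathcal H_{E-m}$. By hypothesis, $\Phi$ is a superposition of scattering states with all velocities to the left of $O$. Hence $\Phi\times\Psi$ lies in the range of $W^+$. By induction, $W^+$ is onto.

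The complex conjugate theory, with time reversed, also satisfies (A1)–(A3). This gives the result for $t\to-\infty$. $\square$

*Remark.* For a neutral particle of isolated mass, one may take the usual Haag–Ruelle operators as $R_j(t)$. They are uniformly bounded on each $\mathcal H_E$ and polynomially bounded in norm, which suffices in the proof of *ii.)*. Thus $W^\pm$ extend the Haag–Ruelle wave operators.

# Part IV. The $\varphi^4_2$ Model

## 8. The two-phase region

### 8.1 Definition and known results

Let $\psi,\pi$ be the free time-zero fields of mass one. Let $\mathcal M(I)$ be their local von Neumann algebras, $H_0$ their Hamiltonian and $\omega_0$ their vacuum. Put
$$\xi=(8\lambda)^{-1/2},\qquad\varphi=\xi+\psi,\qquad V(\varphi)=\lambda(\varphi^2-\xi^2)^2=\tfrac12\psi^2+\sqrt{2\lambda}\,\psi^3+\lambda\psi^4,$$
$$H_l=H_0+\int_{-l}^l{:}V(\varphi)-\tfrac12\psi^2{:}\,dx,\qquad E_l=\inf\operatorname{spec}H_l.$$

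**Theorem 8.1** (known results).

*i.)* (Glimm and Jaffe [GJ1], Cannon and Jaffe [CJ].) *For $A\in\mathcal M(I)$, the operator $e^{itH_l}Ae^{-itH_l}$ is independent of large $l$ and lies in $\mathcal M(I+[-|t|,|t|])$. This dynamics extends to a causal, locally normal, continuous action of the Poincaré group, which commutes with $\varphi\mapsto-\varphi$.*

*ii.)* (Glimm, Jaffe and Spencer [GJS]; see also [F, I].) *For small $\lambda$, the Euclidean measures with interaction in $[-l,l]^2$ converge. The limit defines a pure, locally normal vacuum, invariant under the Poincaré group and the space reflection. It differs from its image under $\varphi\mapsto-\varphi$; we call the two states $\omega_\pm$. Their mass gap is bounded below, uniformly in $\lambda$.*

*iii.)* (Glimm and Jaffe [GJ1, GJ2].) *In these sectors $\pm{:}\varphi^j{:}(h)\le C_\lambda(H+1)$ for $j\le3$, if $|h|\le1$ is supported in a unit interval. Conjugating $H$ or $P$ by a Weyl operator shifts the fields in its formal expression. In particular, the field equation holds as an identity of forms.*

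*iv.)* (Araki [A], Buchholz and Lechner [BL].) *The free net satisfies duality, and there is a type I factor $\mathcal N$ with $\mathcal M(1,\infty)\subset\mathcal N\subset\mathcal M(0,\infty)$.*

Take $\mathcal N(j)\cap\mathcal N(j+1)'$ as the $j$-th cell. It is a type I factor contained in $\mathcal M(j,j+2)$. The cells $a\le j<b$ generate an algebra containing $\mathcal M(a+1,b)$. So (A1) holds, and so does (A2), except for the split property.

**Theorem 8.2.** *For sufficiently small $\lambda>0$, the vacua $\omega_\pm$ satisfy (A1)–(A3). Hence the wave operators $W^\pm$ are unitary onto*
$$\mathcal H_{++}\oplus\mathcal H_{+-}\oplus\mathcal H_{-+}\oplus\mathcal H_{--},$$
*and the scattering matrix $W^{+*}W^-$ is unitary in each sector. The mass operator has an eigenvalue in $\mathcal H_{+-}$ and in $\mathcal H_{-+}$.*

We shall show that, as $\lambda\to0$, every background state has a part that is locally close to a free vacuum centred at $\pm\xi$. A flip argument then identifies that part exactly.

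### 8.2 The field stays near the wells

Let $\delta(y)=\operatorname{dist}(y,\{\pm\xi\})$. Fix $f_0\in C_c^\infty(0,1)$ of integral one, symmetric about $1/2$.

**Lemma 8.3.** *There are $c,C>0$, independent of small $\lambda$, with the following property. If $G$ is $c\,\delta(\varphi(f_0))^2$ or $\lambda{:}\varphi^2{:}(1_{[0,1]})$, then in both vacuum sectors*
$$G^{(n)}:=\sum_{j=-n}^{n-1}G(j)\le H+Cn+C_\lambda.$$

*Proof.* Consider the Euclidean partition function of a union of unit squares, with $\exp\int G\,d\tau$ inserted in each square. We first bound it by $e^{C\cdot\text{area}}$.

By the conditioning inequality [GRS2], we may impose Neumann conditions on all lattice lines, with matching Wick order. For the first choice of $G$, this costs a factor two in $c$ and a constant per square.

In one square, write $\varphi=y+\eta$ with $\eta$ of mean zero, and put $A=1+\lambda y^2$. The term $-\frac12{:}\psi^2{:}$ cancels the Gaussian weight of $y$. The remaining exponent is at most
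$$-V(y)+CA+4c\,\delta(y)^2+\big(\tfrac34+O(\lambda)\big)\!\int{:}\eta^2{:}+4c\!\int\eta(\tau,f_0)^2d\tau-\int{:}R(\eta){:},$$
where
$$R(\eta)=\lambda(6y^2\eta^2+4y\eta^3+\eta^4)\ge\lambda(y^2\eta^2+\eta^4/5).$$
The covariance of $\eta$ is at most $(1+\pi^2)^{-1}$. So for small $c$, the exponentials of the two quadratic terms have bounded third moments.

With a momentum cutoff $\Lambda$, the lower bound on $R$ gives ${:}R{:}\ge-CA\log^2\Lambda$. The cutoff changes $\int{:}R{:}$ by $O(A\Lambda^{-\kappa})$ in $L^2$. Nelson's estimate [GJ2] therefore gives $\mathbb E\exp(-3\int{:}R{:})\le e^{CA^2}$.

Now $V(y)\ge\delta(y)^2/8$, and $V(y)=\lambda^{-1}(A-9/8)^2$. For small $\lambda$, half of $V$ thus dominates $CA^2$ up to a constant, and the integral over $y$ is bounded. This proves the area bound.

Next compute the partition function of $H_l-G^{(n)}$ over a time $T$ by transfer in the $x$-direction. The strip $|x|\le n$ has a symmetric, positivity preserving transfer operator. By repeated Schwarz inequalities and the area bound, its norm is at most $e^{CnT}$. The two outer strips contribute the partition function of $H_{l-n}$. Since $E_l$ decreases in $l$ [GRS1], we obtain
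$$G^{(n)}\le H_l-E_l+Cn.$$

The ground state of $H_l$ has overlap at least $e^{-C_\lambda l}$ with the free vacuum [GRS1]. By logarithmic convexity of the partition function in $T$, the expectation of $\exp\int_{-b}^bG^{(n)}d\tau$ in the square $[-l,l]^2$ is therefore at most $e^{2b(Cn+C_\lambda)}$ for large $l$. Let $l\to\infty$. The Feynman–Kac formula and repeated Schwarz inequalities [GJ2] convert this bound into the claim. $\square$

### 8.3 Local compactness

For $h\in C_c^\infty$ and $\epsilon_q=(1+q^2)^{1/2}$, put
$$A_q(h)=\epsilon_q^{1/2}\psi(he^{-iqx})+i\epsilon_q^{-1/2}\pi(he^{-iqx}).$$
The next lemma is a variant of the local number estimates of [GJ1].

**Lemma 8.4.** *Consider a bounded family of locally normal positive functionals $\sigma$. Suppose that, for every $h$,*
$$\sigma\big(A_q(h)^*A_q(h)\big)\le C_h\,\epsilon_q^{-2}.\tag{8.1}$$
*Then the family is norm precompact on each $\mathcal M(I)$. For fixed $\lambda$ and $E$, the vector states of energy below $E$ in a vacuum sector satisfy (8.1).*

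*Proof.* Choose smooth $s,c$ with $s^2+c^2=1$, where $s$ has compact support and equals one on $I$. The fields $s\psi_1+c\psi_2$ and $s\pi_1+c\pi_2$ are canonical. In $\sigma\otimes\omega_0$ they define a functional $\tilde\sigma$ on the Weyl algebra, which agrees with $\sigma$ over $I$.

Up to normalisation, their annihilation operators act on the GNS vector as $A_q(s)_1+A_q(c-1)_2$. The state $\omega_0$ satisfies (8.1). So these vectors and their $q$-derivatives have norm $O(1/\epsilon_q)$.

Hence $\tilde\sigma$ has bounded expectation of $d\Gamma(\epsilon^{1/2}+x^2)$. This operator dominates the particle number and has compact resolvent. Thus the $\tilde\sigma$ form a precompact set of Fock density matrices.

For the last statement, conjugate $H\pm P\ge0$ by $e^{i\psi(f)}$. This bounds $\pm\pi(f)$ and $\pm\psi(f')$ by $C(H+\|f\|_2^2)$. Together with Theorem 8.1 *iii.)*, it shows that $A_q(h)1_E$ is bounded, and that
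$$(H+\epsilon_q)A_q(h)=A_q(h)H+\epsilon_q^{-1/2}B_q,$$
where the form $B_q$ is bounded by $C(H+1)$ uniformly in $q$. Therefore
$$\|A_q(h)1_E\|\le E\epsilon_q^{-1}\|A_q(h)1_E\|+C\epsilon_q^{-1},$$
which gives (8.1). $\square$

So a background state $\omega'$ is locally normal, and the fields have finite second moments in it.

Buchholz's bound [B] states that $\int\|B(x)\Psi\|^2dx\le C_E\|\Psi\|^2$ for energies below $E$, if $B$ is almost local with compact energy-momentum transfer outside the forward cone. Hence $\omega'(B^*B)=0$. It follows that $\omega'$ is translation invariant and satisfies the spectrum condition.

Let $\chi=\chi_0(\varphi(f_0)/\xi)$. Here $\chi_0\geq 0$ is smooth, vanishes on $(-\infty,-\frac12]$, and satisfies $\chi_0(y)^2+\chi_0(-y)^2=1$.

**Lemma 8.5.** *For all background states $\omega'$, the functionals $\omega'(\chi\,\cdot\,\chi)$ satisfy (8.1), with constants independent of $\lambda$.*

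*Proof.* Let $H'$ and $\Omega'$ be the Hamiltonian and the GNS vector of $\omega'$. Averaging the approximating states in time does not change $\omega'$. So we may take them to be mixtures of vectors $\Psi$ whose energy lies within $\varepsilon$ of some value $E_1\le E$.

Let $W$ be a local Weyl operator, and let $g\in C_c^\infty$ satisfy $g(u)\le u$ for $u\ge-E$. Then
$$\operatorname{Re}\int\hat g(t)\langle\Psi,W^*\tau_t(W)\Psi\rangle\,dt=\langle W\Psi,g(H-E_1)W\Psi\rangle+O(\varepsilon)\le\langle\Psi,(W^*HW-H)\Psi\rangle+O(\varepsilon).$$
For $W=e^{\pm is\pi(f)}$, the mean of $W^*HW-H$ over the two signs is
$$\tfrac{s^2}2\big(\|f'\|_2^2+{:}V''(\varphi){:}(f^2)\big)+\lambda s^4\!\int f^4.$$
Pass to the limit using Lemma 8.3. Then let $\varepsilon\to0$, remove the cutoff in $g$, and let $s\to0$. This gives
$$2\langle\pi(f)\Omega',H'\pi(f)\Omega'\rangle\le\|f'\|_2^2+C\|f\|_2^2.\tag{8.2}$$

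Let $\varrho(dp_0,dp)$ be the spectral measure of $\psi$ in $\omega'$, symmetrised in $p$. We have $\pi(f)\Omega'=iH'\psi(f)\Omega'$. So the commutation relations give $2p_0\,d\varrho=d\varsigma_p(p_0)\,dp$, with probability measures $\varsigma_p$ on $[|p|,\infty)$. By (8.2), $\int(p_0^2-p^2)\,d\varsigma_p\le C$.

Consequently $\|\pi(f_0)\Omega'\|\le C$. For $\int f=0$ we also get
$$\big\|\big(\epsilon_q^{1/2}\psi(f)+i\epsilon_q^{-1/2}\pi(f)\big)\Omega'\big\|^2\le C\int|\hat f(p)|^2\,\frac{(\epsilon_q-|p|)^2+1}{|p|\,\epsilon_q}\,dp.$$
Take $f=he^{-iqx}-c_qf_0$, where $c_q=\int he^{-iqx}dx$ decays rapidly in $q$. The right side is then $O(\epsilon_q^{-2})$.

The commutator of $A_q(h)$ with $\chi$ decays rapidly in $q$. Finally, $|\psi(f_0)|\le3\delta(\varphi(f_0))$ on the support of $\chi$, so $\|\psi(f_0)\chi\Omega'\|\le C$ by Lemma 8.3. These bounds give (8.1). $\square$

### 8.4 Proof of Theorem 8.2

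The free vacuum is split, so the flip $\Sigma$ exists on the doubled Fock space. Put $u_t=\Sigma e^{it\widehat H_l}\Sigma e^{-it\widehat H_l}$. The interaction away from the cut commutes with $\Sigma$. So by Trotter's formula and finite propagation speed, $u_t$ is local and independent of large $l$. It converges strongly to its free version as $\lambda\to0$.

Choose a real Schwartz function $f$ of integral one, independent of $\lambda$, whose frequencies are less than half the mass gap. Put $S=\Sigma\int f(t)u_t\,dt$. This operator is self-adjoint and obeys the exchange relation. The products $S(a)S(b)$ belong to the quasi-local algebra of the doubled chain, and they transfer less energy than the gap.

Label the vacua so that $\omega_+(\chi^2)\ge\frac12$. By symmetry, it suffices to consider background states with $\omega'(\chi^2)\ge\frac12$. The state $\omega_+$ is one of them.

*Step 1: for small $\lambda$, all such states satisfy $(\omega'\otimes\omega_+)(S^2)>0$.*

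Take any sequence of such states with $\lambda\to0$. Along a subsequence, their density matrices on each $\mathfrak A(I)$ converge in the weak operator topology. As a function of $\psi$, the operator $\chi$ tends strongly to $1$. So the limits are also those of $\omega'(\chi\,\cdot\,\chi)$, and by Lemmas 8.4 and 8.5 the latter converge in norm.

The limits therefore define a locally normal functional $\sigma$ with $\sigma(1)\ge\frac12$. It is invariant under integer translations and has finite second moments.

Let $X_\lambda\ge0$ be uniformly almost local and converge strongly to $X$. Approximating by finite rank operators gives
$$\liminf\omega'(X_\lambda)\ge\sigma(X).\tag{8.3}$$
Apply this to $B^*B$, where $B$ is a local operator smeared in time with negative frequencies. It follows that $\sigma$ is a ground state of the free dynamics, with tempered two-point function. All free annihilation operators then vanish on its GNS vector, so $\sigma=\sigma(1)\omega_0$.

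This applies both to $\omega'$ and to $\omega_+$. The inequality (8.3) on the doubled chain now gives
$$\liminf(\omega'\otimes\omega_+)(S^2)\ge\tfrac14(\omega_0\otimes\omega_0)(\Sigma)^2>0.$$

*Step 2: assumption (A3).*

Fix such a $\lambda$. In the GNS space of $\omega'\otimes\omega_+$, the vector $S(a)S(b)(\Omega'\otimes\Omega_+)$ has energy below the gap. So its second factor is $\Omega_+$. If $A\Omega_+=0$, the exchange relation gives
$$S(a)S(b)(A\Omega'\otimes\Omega_+)\to0\qquad(a\to-\infty,\ b\to\infty).$$
Let $\sigma'$ be a limit point, as $\ell\to\infty$, of the functionals
$$X\mapsto\operatorname{av}\,(\omega'\otimes\omega_+)\big(S^2(a)S^2(b)X_1\big).$$
It is positive, bounded by $C\omega'$, and vanishes on $A^*A$ whenever $A\Omega_+=0$. Since $\omega_+$ is pure, $\sigma'$ is a multiple of $\omega_+$. The mean ergodic theorem gives $\sigma'(1)\ge(\omega'\otimes\omega_+)(S^2)^2>0$.

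*Step 3: the split property.*

For $\omega'=\omega_+$ we have $S(0)S(b)\Omega_+^{\otimes2}=c_b\,\Omega_+^{\otimes2}$. By clustering and Step 1, $|c_b|$ has a positive limit as $b\to\infty$. Hence the quasi-local operators $\Sigma S(b)$ have a non-zero weak limit point $X$ on $\mathcal H_{++}\otimes\mathcal H_{++}$.

It satisfies $XA=(\Sigma A\Sigma)X$ for all local $A$, so by irreducibility it is a multiple of a unitary. Thus $(\omega_+\otimes\omega_+)\circ\operatorname{Ad}\Sigma$ is a vector state. Its restriction to the first copy is the product of the left and right restrictions of $\omega_+$.

This product state is therefore quasi-equivalent to the pure state $\omega_+$. So both half-chains generate type I factors, which is the split property.

Theorem 1.5 now applies. Since $\mathcal H_{+-}\ne0$ is spanned by scattering states, and each of these contains a particle from $\mathcal H_{+-}$, we have $\mathcal H^{(1)}\cap\mathcal H_{+-}\ne0$. The same holds for $\mathcal H_{-+}$. $\square$
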